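\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\m}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\varrho}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Codimension three for the singular set\\ of anisotropic harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
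\maketitle
\vspace{-1.5cm}

\begin{abstract}
We consider manifold constrained minimizers of quadratic energies lying in a fixed neighbourhood of the Dirichlet integral. We show that their singular set is $(n-3)$-rectifiable, with locally finite Minkowski content, and that their gradient is locally in weak $L^{3}$. The target is simply connected. For $n\ge 4$ it is also subject to a spectral condition, which holds for instance for every Riemannian two-sphere.
\end{abstract}

\tableofcontents

\section*{Introduction}
We establish sharp bounds on the singular set for a class of constrained variational problems in which no monotonicity formula is available. The functionals under consideration are
\begin{equation}\label{fun}
W^{1,2}(\Omega,\m)\ni v\mapsto \mathcal{E}(v,\Omega):=\int_{\Omega}A(z,v)Dv\cdot Dv \ dz,
\end{equation}
where $\Omega\subset\R^{n}$ is open, $n\ge3$, and $\m\subset\R^{N}$ is a compact submanifold. The tensor $A=(A^{\alpha\beta}_{ij})$ is close to the identity, and no algebraic structure is imposed on it. The assumptions are listed in Section \ref{S1}. The singular set $\Sigma(u)$ of a local minimizer $u$ is the complement of the largest open set on which $u$ is continuous.

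Let us recall what is known about its size. For the Dirichlet integral, Schoen \& Uhlenbeck \cite{SU1} proved that $\dim_{\mathcal H}\Sigma(u)\le n-3$. Giaquinta \& Giusti \cite{GG2} obtained this bound for bounded minimizers when the coefficients split as $A^{\alpha\beta}_{ij}=g^{\alpha\beta}(z)h_{ij}(z,v)$. Simon \cite{Sim1} proved that $\Sigma(u)$ is rectifiable for analytic targets. Following the work of Cheeger \& Naber \cite{CN}, Naber \& Valtorta \cite{NV} removed analyticity and obtained sharp Minkowski and weak $L^{3}$ estimates. All these results rest on the monotonicity of the scaled energy, which is a consequence of the isotropy of the integrand in the domain variables. For general coefficients, the theory of Giaquinta \& Giusti \cite{GG1}, Hardt, Kinderlehrer \& Lin \cite{HKL1,HKL2} and Luckhaus \cite{Luc} gives $\mathcal H^{n-2}(\Sigma(u))=0$ and, via Gehring's lemma, a dimension slightly smaller than $n-2$. The optimal estimate is an open problem, as pointed out by Contreras \& Lamy \cite{CL}. For the Oseen--Frank energy, Lin \& Liu \cite{LL} asked whether singularities are isolated and whether they stay away from the boundary. The second question has recently been answered by Dai, Fu, Wang \& Wang \cite{DFWW}.

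Here we obtain the optimal interior estimate for all the coefficients in a neighbourhood of the identity.

\begin{theorem}\label{T1}
Let $n\ge3$ and let $\m$ satisfy $(\m1)$--$(\m3)$. There is $\delta_{0}=\delta_{0}(n,\m)>0$ with the following property. If $A$ satisfies $(\mathrm{A1})$--$(\mathrm{A2})$ and $u$ is a local minimizer of \eqref{fun}, then $\Sigma(u)$ is countably $(n-3)$-rectifiable and, for every compact set $K\subset\Omega$ and every $\rr\in(0,1]$,
\begin{equation}\label{main}
\big|\{z\in K\colon \dist(z,\Sigma(u))<\rr\}\big|+\big|\{z\in K\colon |Du(z)|>1/\rr\}\big|\le c\rr^{3}.
\end{equation}
Moreover, $\mathcal H^{n-3}(\Sigma(u)\cap K)\le c$. The constant $c=c(n,\m,A,K,\Omega)$ is independent of $u$.
\end{theorem}

Assumption $(\m3)$ concerns the Jacobi operators of the three-dimensional tangent maps into $\m$. It holds for two-spheres with arbitrary metrics, for their products and for complex projective spaces, see Remark \ref{R1}. In the lowest dimension it can be dropped.

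\begin{theorem}\label{T2}
If $n=3$, the conclusions of Theorem \ref{T1} hold under $(\m1)$--$(\m2)$ alone. In particular, the number of singular points of $u$ in $K$ is bounded independently of $u$.
\end{theorem}

The minimizer $\R^{3}\times\R^{n-3}\ni(x,y)\mapsto x/|x|\in\Sp$ of the Dirichlet integral \cite{BCL} shows that the exponents cannot be improved. The results are perturbative. They do not cover the Oseen--Frank energy with arbitrary elastic constants, and we do not know whether $(\m3)$ is necessary for $n\ge4$.

The main point is that the exponents are exact for a \emph{fixed} $\delta_{0}$. A compactness argument, such as the one used for parametric integrands in \cite{ASS}, leads only to a dimension $n-3+o(1)$ as $\delta_{0}\to0$. Indeed, the anisotropy does not fade under blow-up, so the same small error is made at every scale. These errors could add up in two ways: the approximate tangent plane of $\Sigma(u)$ could keep turning, as for a snowflake curve, and the scaled energy could slowly regain what it has lost. In Section \ref{S3} we rule out the first possibility by a summable estimate for the failure of translation invariance along $\Sigma(u)$. The estimate comes from comparing two parallel slices of $u$ with each other, and it does not require $u$ to approach a homogeneous map. In Section \ref{S4} we deal with the second possibility. By Sard's theorem there are many energy levels which can be crossed upwards only on a set of small $(n-3)$-dimensional content.

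Several tools are borrowed. The linearization at a cylindrical tangent map goes back to \cite{Sim1}. Cone splitting, neck regions and coverings by energy drop come from \cite{CN,JN,NV}, and the stopping rule based on the tilt of a plane comes from \cite{DS}.

\section{Notation, assumptions and setting}\label{S1}
We set $k:=n-3$ and write points of $\R^{n}$ as $z=(x,y)\in\R^{3}\times\R^{k}$. Open balls of $\R^{n}$ and $\R^{k}$ are denoted by $B_{s}(z)$ and $B'_{s}(y)$, and the centre is omitted when it is the origin. The symbol $\nabla$ stands for the gradient in $x$. The letter $c\ge1$ denotes a constant which may change from line to line. Unless further arguments are displayed, it depends only on
\[
\texttt{data}:=(n,N,\m).
\]
We let $\DD:=\{1,\frac12,\frac14,\dots\}$ and
\[
u_{z,s}(w):=u(z+sw),\qquad \theta(z,s):=s^{2-n}\int_{B_{s}(z)}|Du|^{2} \ dw.
\]
For $k$-dimensional subspaces $V,V'$ of $\R^{n}$, $d(V,V')$ is the operator norm of the difference of the orthogonal projections, and $D_{V}u$ is the restriction of $Du$ to $V$. For a $3\times k$ matrix $L$ we write $D_{L}u:=D_{y}u+\nabla u\,L$. This is the derivative of $u$ along the graph $\{(Ly,y)\}$ of $L$.

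A map $u\in W^{1,2}_{\rm loc}(\Omega,\m)$ is a \emph{local minimizer} of \eqref{fun} if $\mathcal E(u,U)\le\mathcal E(v,U)$ for all open $U\Subset\Omega$ and all $v\in W^{1,2}(U,\m)$ with $u-v\in W^{1,2}_{0}(U,\R^{N})$. The coefficient $A(z,v)$ is a symmetric endomorphism of $\R^{N\times n}$ such that
\begin{flalign*}
&(\mathrm{A1})\ \ \|A\|_{C^{3}(\Omega\times\m)}<\infty,&\\
&(\mathrm{A2})\ \ \|A(z,\cdot)-\mathrm{Id}\|_{C^{3}(\m)}\le\delta_{0}\ \text{ for all } z\in\Omega.&
\end{flalign*}
All norms are taken invariant under rotations of $\R^{n}$.

Let $\T$ be the set of non-constant, $0$-homogeneous local minimizers $\varphi\colon\R^{3}\to\m$ of the Dirichlet integral. These maps are smooth away from the origin \cite{SU1}, and they restrict to harmonic maps on $\Sp$. We denote by $J_{\varphi}$ the Jacobi operator of this restriction, that is, the self-adjoint operator on the sections of $\varphi^{*}T\m$ over $\Sp$ associated with the second variation of $\frac12\int_{\Sp}|\nabla\varphi|^{2}$. The stability of $\varphi$ and the sharp Hardy inequality give, see \cite{SU2},
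\begin{equation}\label{hardy}
J_{\varphi}\ge-\tfrac14\qquad\text{for all }\varphi\in\T .
\end{equation}
On the target we assume that
\begin{flalign*}
&(\m1)\ \ \m \text{ is a smooth, compact submanifold of $\R^{N}$ without boundary},&\\
&(\m2)\ \ \m \text{ is connected and simply connected},&\\
&(\m3)\ \ \text{some number in } [-\tfrac14,0) \text{ is not an eigenvalue of $J_{\varphi}$ for any } \varphi\in\T.&
\end{flalign*}
We write the number in $(\m3)$ as $\gamma^{2}-\gamma$, with $\gamma\in(0,\frac12]$.

\begin{remark}\label{R1}
Condition $(\m3)$ holds if $J_{\varphi}>-\frac14$ for all $\varphi\in\T$. This covers every Riemannian two-sphere: harmonic maps from $\Sp$ into it are holomorphic or antiholomorphic, so they minimize energy in their homotopy class and $J_{\varphi}\ge0$. Products of such spheres are covered as well. Condition $(\m3)$ also holds if $\T$ is at most countable up to isometries of $\R^{3}$ and of $\m$. By the classification of Gianocca, Guerra \& Ziener \cite{GGZ}, this is the case for $\mathbb{CP}^{m}$.
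\end{remark}

\begin{definition}
For $\delta\in(0,\frac12]$, we write $u\in\K_{\delta}$ if $u$ is a local minimizer of \eqref{fun} for some $\Omega\supset B_{1/\delta}$ and some $A$ with $\|A-\mathrm{Id}\|_{C^{3}(\Omega\times\m)}\le\delta$.
\end{definition}

The map $u_{z,s}$ is always regarded as a minimizer for the coefficients $A(z+s\,\cdot,\cdot)$. For $s\le1$, this rescaling multiplies the quantity $[A]:=\|D_{z}A\|_{C^{2}(\Omega\times\m)}$ by at most $s$. Assumptions $(\m1)$--$(\m2)$ are in force from now on.

\section{Preliminaries}\label{S2}
We first collect the classical facts which follow from minimality. Then we describe the balls on which a minimizer is close to a map of $\T$. Assumption $(\m3)$ plays no role in this section.

\subsection{Known regularity results}
Comparison maps are provided by the extension theorem of Hardt \& Lin \cite[Section 6]{HL}. We use it in the form given in \cite[Lemma 5]{DF}, with exponent $2$.

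\begin{lemma}\label{ext}
Let $U$ be a bounded Lipschitz domain. Let $v\in W^{1,2}(U,\R^{N})$ take values in the convex hull of $\m$ and have trace in $\m$. Then some $\tilde v\in W^{1,2}(U,\m)$ has the same trace and satisfies $\int_{U}|D\tilde v|^{2}\le c\int_{U}|Dv|^{2}$.
\end{lemma}

\begin{lemma}\label{basic}
There are positive $\Lambda,\eps_{0},\bar\delta$, depending on \emph{\texttt{data}}, such that the following holds.
\begin{itemize}
\item[i.] If $u\in\K_{\bar\delta}$ and $B_{2s}(z)\Subset\Omega$, then $\theta(z,s)\le\Lambda$.
\item[ii.] If in addition $s\le1$ and $\theta(z,s)\le\eps_{0}$, then $\|u_{z,s}\|_{C^{3}(B_{1/4})}\le c$.
\item[iii.] If $u_{j}\in\K_{\delta_{j}}$ and $\delta_{j}\to0$, then a subsequence converges to a local minimizer $u\colon\R^{n}\to\m$ of the Dirichlet integral, strongly in $W^{1,2}_{\rm loc}(\R^{n})$ and in $C^{2}_{\rm loc}(\R^{n}\setminus\Sigma(u))$.
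\end{itemize}
\end{lemma}

\begin{proof}
These facts are standard \cite{HKL1,HKL2,Luc}. We recall the argument in order to check that the constants are uniform. Apply Lemma \ref{ext} to the interpolation, by a cutoff function, between $u$ and its average $\bar u$ on $B_{2s}(z)$. Minimality and hole filling give
\begin{equation}\label{cacc}
\theta(z,s)\le cs^{-n}\int_{B_{2s}(z)}|u-\bar u|^{2} \ dw .
\end{equation}
Since $\m$ is bounded, (\emph{i.}) follows.

For $u\in\K_{\delta}$ and $\psi\in C^{\infty}_{c}(\Omega,\R^{N})$, the Euler--Lagrange system yields
\[
\Big|\int Du\cdot D\psi\Big|\le c\int\big(\delta|Du||D\psi|+|Du|^{2}|\psi|\big).
\]
Harmonic approximation and \eqref{cacc} then give $\theta(z,\vartheta s)\le c\vartheta^{2}\theta(z,s)$ for any fixed $\vartheta\le\frac18$, provided that $\delta$ and $\theta(z,s)$ are small. Iterating, we get a uniform H\"older estimate. The regularity theory for H\"older continuous solutions \cite[Chapter VI]{Gia} gives (\emph{ii.}).

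For (\emph{iii.}) we argue as in \cite[Lemma 11]{DF}. By \eqref{cacc} and Gehring's lemma, $Du_{j}$ is locally bounded in $L^{q}$ for some $q>2$. Let $u$ be a weak limit, and let $v$ be an $\m$-valued competitor with $v=u$ outside $B_{R}$. Join $u$ to $u_{j}$ across $B_{R+h}\setminus B_{R}$ by a cutoff function and Lemma \ref{ext}. Letting $j\to\infty$ and then $h\to0$, we find $\limsup_{j}\int_{B_{R}}|Du_{j}|^{2}\le\int_{B_{R}}|Dv|^{2}$. Hence $u$ is a minimizer, and the choice $v=u$ gives strong convergence. The $C^{2}$ convergence follows from (\emph{ii.}).
\end{proof}

Where $u\in\K_{\delta}$ is of class $C^{3}$, the Euler--Lagrange system and the twice differentiated constraint combine into
\begin{equation}\label{el}
\mathbf a^{\alpha\beta}(z,u)\,\partial_{\alpha}\partial_{\beta}u=\mathbf b(z,u)(Du,Du)+\mathbf c(z,u)Du .
\end{equation}
Here $\mathbf a=\mathrm{Id}+P(u)(A-\mathrm{Id})$, where $P(u)$ is the projection onto $T_{u}\m$. We extend the coefficients to $u\in\R^{N}$ by means of the nearest point projection and a cutoff. In $C^{2}$, they differ by at most $c\delta$ from those of the harmonic map system. Their $z$-derivatives, and $\mathbf c$ itself, are bounded by $c[A]$.

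For a minimizer of the Dirichlet integral, $\theta(z,\cdot)$ is non-decreasing, and it is constant only if the map is $0$-homogeneous about $z$, see \cite{SU1}. The following weak form of monotonicity passes to our setting.

\begin{lemma}\label{slow}
For every $\tau\in(0,1)$ there is $\delta>0$ such that all $u\in\K_{\delta}$ satisfy
\[
\theta(z,s)\le\theta(z,s')+\tau\qquad\text{whenever } |z|\le1/\tau \text{ and } 0<\tau s'\le s\le s'\le1/\tau .
\]
\end{lemma}

\begin{proof}
Otherwise the maps $u_{z,s'}$ would produce, by Lemma \ref{basic} (\emph{iii.}), a Dirichlet minimizer violating monotonicity.
\end{proof}

\subsection{Cylinders and their densities}
The set $\T$ is invariant under $O(3)$ and, by Lemma \ref{basic}, it is compact in $C^{\infty}(\Sp)$. If $\nabla\varphi\,b\equiv0$ for some $b\in\R^{3}\setminus\{0\}$, then $\varphi(x)=\lim_{t\to\infty}\varphi(x+tb)=\varphi(b)$ for almost every $x$, which is excluded. By compactness,
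\begin{equation}\label{nondeg}
|b|\le c\max_{\Sp}|\nabla\varphi\,b|\qquad\text{for all }\varphi\in\T,\ b\in\R^{3}.
\end{equation}
A \emph{cylinder} is a map $\varphi\circ\pi$, where $\varphi\in\T$ and $\pi\colon\R^{n}\to\R^{3}$ is linear with $\pi\pi^{T}=\mathrm{Id}$. Its \emph{axis} $\ker\pi$ coincides with its singular set. A non-constant, $0$-homogeneous Dirichlet minimizer on $\R^{n}$ which is invariant along a $k$-dimensional subspace is a cylinder \cite[Section 5]{SU1}. We denote by $\mathcal D$ the set of the values $\theta(0,1)$ of all cylinders.

\begin{lemma}\label{sard}
The set $\mathcal D$ is compact and has empty interior.
\end{lemma}

\begin{proof}
Up to a dimensional factor, $\mathcal D$ is the set of the energies on $\Sp$ of the maps in $\T$. Fix $\varphi\in\T$. By the Lyapunov--Schmidt reduction \cite[Chapter 3]{Sim2}, the energies of the harmonic maps $\Sp\to\m$ near $\varphi$ are critical values of a smooth function on a ball of the finite dimensional space $\ker J_{\varphi}$. By Sard's theorem they form a null set. The compactness of $\T$ concludes the proof.
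\end{proof}

\begin{definition}
The ball $B_{s}(z)$ is \emph{$\eps$-cylindrical with axis $V$} if $u_{z,s}\in\K_{\eps}$ and $u_{z,s}$ is within distance $\eps$, in $W^{1,2}(B_{1/\eps})$, of a cylinder with axis $V$. It is \emph{$\sigma$-rough} if
\begin{equation}\label{rough}
s^{2-n}\int_{B}|D_{V}u|^{2} \ dw\ge\sigma
\end{equation}
for every $k$-dimensional subspace $V$ and every ball $B\subset B_{4s}(z)$ of radius $s/4$.
\end{definition}

For $\sigma\le1$, a $\sigma$-rough ball is not $(\sigma/4)$-cylindrical.

\begin{lemma}\label{close}
Fix $R\ge1$, let $B_{s}(z)$ be $\eps$-cylindrical with axis $V$, and let $o(1)$ denote quantities which tend to zero with $\eps$, uniformly in $u$.
\begin{itemize}
\item[i.] On $\{w\in B_{R}\colon\dist(w,V)\ge1/R\}$, the $C^{2}$ distance of $u_{z,s}$ from the cylinder is $o(1)$.
\item[ii.] If $B_{s'}(z')$ is $\eps$-cylindrical with axis $V'$, with $|z-z'|\le Rs$ and $s/R\le s'\le Rs$, then $d(V,V')+s^{-1}\dist(z'-z,V)=o(1)$.
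\end{itemize}
\end{lemma}

\begin{proof}
Both claims follow from Lemma \ref{basic} (\emph{iii.}) and the compactness of $\T$. In (\emph{ii.}), the limit of $u_{z,s}$ is at the same time a cylinder and a translated cylinder, and the two singular sets must agree.
\end{proof}

For $\rr>0$ we let $Z_{\rr}$ be the set of points $z$ such that $u$ is not $\rr^{-1}$-Lipschitz on $B_{\rr}(z)\cap\Omega$. We also set $Z_{0}:=\Sigma(u)$. The next lemma is the cone splitting principle of \cite{CN}.

\begin{lemma}\label{split}
Given $\eps,\eta\in(0,\frac12]$, there are $\lambda\in\DD$, $\lambda\le\eta/4$, and $\delta>0$ with the following property. Let $u\in\K_{\delta}$, $\rr\ge0$, $z\in Z_{\rr}\cap B_{2}$ and $s\in(0,1]$, with $s\ge\rr/\lambda$. If $B_{s}(z)$ is not $\eps$-cylindrical, then the set
\[
\{w\in B_{4s}(z)\colon\theta(w,s/\lambda)-\theta(w,\lambda s)\le\lambda\}
\]
lies within distance $\eta s$ of an affine $(k-1)$-plane. For $k=0$ this means that it is empty.
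\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\lambda_{j}\to0$ and with $\delta_{j}$ as small as we please in terms of $\lambda_{j}$. Rescale so that $z=0$ and $s=1$. The set in the statement contains $k+1$ points, each at distance at least $\eta$ from the affine span of the previous ones. Let $w_{0},\dots,w_{k}$ be their limits, and let $u$ be the limit map. By Lemma \ref{slow}, every $\theta(w_{i},\cdot)$ is constant. Hence $u$ is homogeneous about each $w_{i}$, and thus invariant along $V:=\operatorname{span}\{w_{i}-w_{0}\}$. The origin is singular for $u$, because $C^{2}$ convergence near it would contradict $z\in Z_{\rr}$. So $u(w_{0}+\cdot)$ is a cylinder with axis $V$, and $w_{0}\in V$. Therefore $u$ is a cylinder, a contradiction.
\end{proof}

\begin{lemma}\label{gap}
Let $I\subset(0,\infty)\setminus\mathcal D$ be a compact interval. There are $\sigma\in\DD$ and $\delta>0$ with the following property. If $u\in\K_{\delta}$, $w\in B_{8}$, $s\in(0,1]$, $t\in I$ and
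\[
|\theta(w,\sigma s)-t|+|\theta(w,s/\sigma)-t|\le\sigma,
\]
then $k\ge1$, and $B_{s}(z)$ is $\sigma$-rough for all $z\in B_{s}(w)$.
\end{lemma}

\begin{proof}
Otherwise, arguing as above, we find a $0$-homogeneous Dirichlet minimizer $u$ with $\theta(0,1)\in I$, and a $k$-dimensional subspace $V$ such that $D_{V}u=0$ on a ball. If $k=0$ the last condition is void. The set $\R^{n}\setminus\Sigma(u)$ is connected, since $\dim_{\mathcal H}\Sigma(u)\le n-3$. On this set $v:=D_{V}u$ satisfies $|\Delta v|\le C(|v|+|Dv|)$, with $C$ locally bounded. By unique continuation \cite{Aro}, $v\equiv0$. Thus $u$ is a cylinder and $\theta(0,1)\in\mathcal D$, which is impossible.
\end{proof}

\section{Estimates along the singular set}\label{S3}
In this section we study families of balls which remain cylindrical over an arbitrary number of scales. The outcome is Proposition \ref{pack}. In Sections \ref{S31} and \ref{S32} we assume that $k\ge1$ and that $(\m3)$ holds.

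\subsection{Comparison of slices}\label{S31}
\begin{definition}
An \emph{$\omega$-neck} for $u$ consists of a Borel map $a\colon\R^{k}\to\R^{3}$ and a $1$-Lipschitz function $r\colon\R^{k}\to(0,\infty)$ such that $B_{s}(a(y),y)$ is $\omega$-cylindrical with axis $V_{0}:=\{0\}\times\R^{k}$ whenever $s\in\DD$ and $s\ge r(y)$.
\end{definition}

The approximating cylinder may depend on $y$ and $s$, and nothing is assumed below the scale $r(y)$. We take $\omega$ small, and $o(1)$ now refers to $\omega\to0$. By Lemma \ref{close} (\emph{ii.}),
\begin{equation}\label{alip}
|a(y)-a(y')|=o(1)s\qquad\text{if } s\in\DD \text{ and } r(y),\,r(y'),\,|y-y'|\le s .
\end{equation}
For $s\in\DD$ with $s\ge r(y)$ we introduce
\begin{gather*}
Q(y,s):=\{(x,y')\colon s/8\le|x-a(y)|\le4s,\ |y'-y|\le s\},\\
E(y,s):=\min_{L}\ \max_{Q(y,s)}\big(s|D_{L}u|+s^{2}|DD_{L}u|\big),
\end{gather*}
and we denote by $L(y,s)$ a minimizing matrix. The excess $E$ measures only the failure of translation invariance, and not that of homogeneity. By Lemma \ref{close} (\emph{i.}) and \eqref{nondeg}, we have $s|Du|+s^{2}|D^{2}u|\le c$ on $Q(y,s)$, and
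\begin{equation}\label{coer}
|L-L'|\le cs\max_{|x-a(y)|=s/2}|D_{L}u-D_{L'}u|(x,y)\qquad\text{for all }L,L'.
\end{equation}
It follows that
\begin{equation}\label{tilt}
E(y,s)+|L(y,s)|=o(1),\qquad |L(y,s)-L(y,2s)|\le c\big(E(y,s)+E(y,2s)\big),
\end{equation}
the second estimate holding for $s\le\frac12$.

We call the neck \emph{normalized} if $a(0)=0$ and $r\le\omega$ on $B'_{1}$. In this case $[A]\le\omega$, and $a=o(1)$ on $B'_{1}$. For a normalized neck and $|y|\le\frac12$ we set
\begin{equation}\label{defG}
g(y):=r(y)^{\gamma}+\sum_{s\in\DD,\ s\ge r(y)}s^{\gamma}E(y,s),\qquad G:=[A]^{1/2}+\int_{B'_{1/2}}g \ dy,\qquad H(y):=g(y)+G .
\end{equation}
We fix $y_{0}\in B'_{1/4}$ with $g(y_{0})\le cG$, and we put
\[
L:=L(y_{0},1),\quad \bar a(y):=a(y)-a(y_{0})-L(y-y_{0}),\quad f_{y}(x):=u(a(y)+x,y),\quad \rho_{y}:=\max\{r(y),r(y_{0})\}.
\]
Observe that $\bar a=o(1)$. By \eqref{coer} we have $|L(y,1)-L|\le cH(y)$. Summing \eqref{tilt} over the scales between $s$ and $1$, we obtain
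\begin{equation}\label{ptw}
s|D_{L}u|+s^{2}|DD_{L}u|\le cs^{-\gamma}H(y)\qquad\text{on }Q(y,s).
\end{equation}
For a fixed $s\in\DD$ and small $\omega$, a point $(x,y)$ with $s/2\le|x|\le2s$ and $|y|\le\frac12$ belongs to $Q(y',s)$ for all $y'\in B'_{s}(y)\cap B'_{1/2}$. We average \eqref{ptw} over such $y'$. For every $\rho\in(0,1)$ and $\omega\le\omega(\rho)$, this gives
\begin{equation}\label{outer}
|D_{L}u|+|DD_{L}u|\le c(\rho)G\qquad\text{on }\{\rho\le|x|\le2,\ |y|\le\tfrac12\}.
\end{equation}
Integrating along segments parallel to the graph of $L$, we deduce that
\begin{equation}\label{seg}
|f_{y}(x)-f_{y_{0}}(x+\bar a(y))|\le c(\rho)G\qquad\text{for }\rho\le|x|\le1 .
\end{equation}
The next lemma carries this comparison down to the scale $\rho_{y}$. It is the only place where $(\m3)$ is used.

\begin{lemma}\label{slices}
There is $\omega_{1}(\emph{\texttt{data}})>0$ such that, in a normalized $\omega$-neck with $\omega\le\omega_{1}$, the following holds for all $|y|\le\frac12$. We have $|\bar a(y)|\le cH(y)$ and, for $2\rho_{y}\le|x|\le\frac12$,
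\begin{equation}\label{sl}
|f_{y}(x)-f_{y_{0}}(x)|+|x|\,\big|Du(a(y)+x,y)-Du(a(y_{0})+x,y_{0})\big|\le cH(y)|x|^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the system solved by the slices.} In \eqref{el} we freeze the coefficients at $z=0$ and move $\mathbf c$ to the error. We also substitute $D_{y}u=D_{L}u-\nabla u\,L$ in the first and second derivatives. By \eqref{ptw} and $[A]\le G$,
\[
|\mathcal S(f_{y})|\le cH(y)|x|^{-2-\gamma}\qquad\text{for }r(y)\le|x|\le1,
\]
where the operator $\mathcal S(f)=\hat{\mathbf a}(f)\nabla^{2}f-\hat{\mathbf b}(f)(\nabla f,\nabla f)$ does not depend on $y$. Its coefficients are $o(1)$-close in $C^{2}$ to those of the harmonic map system on $\R^{3}$. Hence $F:=f_{y}-f_{y_{0}}$ satisfies
\begin{equation}\label{diff}
\big|\hat{\mathbf a}(f_{y})\nabla^{2}F+\mathbf p\nabla F+\mathbf qF\big|\le cH(y)|x|^{-2-\gamma}\qquad\text{for }\rho_{y}\le|x|\le1 .
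\end{equation}
Here $\mathbf p$ and $\mathbf q$ are given by the fundamental theorem of calculus, and $|x||\mathbf p|+|x|^{2}|\mathbf q|\le c$.

\medskip\noindent\emph{Step 2: a weighted bound.} Set $\tilde H:=H(y)+|\bar a(y)|$. We claim that, for small $\omega$,
\begin{equation}\label{wb}
S:=\tilde H^{-1}\max_{\rho_{y}\le|x|\le1}|x|^{\gamma}|F(x)|\le c .
\end{equation}
Suppose that $S\to\infty$ along a sequence of necks and points $y$, with $\omega\to0$. Let the maximum be attained on $\{|x|=\rho\}$. By \eqref{seg}, $\rho\to0$. Moreover,
\[
m:=\max_{|x|=\rho}|F|=S\tilde H\rho^{-\gamma}\le\diam\m,\qquad \rho_{y}^{\gamma}\le c\tilde H,
\]
so that $(\rho_{y}/\rho)^{\gamma}\le c/S\to0$. Thus, after dilation by $1/\rho$, the annuli $\{\rho_{y}\le|x|\le1\}$ exhaust $\R^{3}\setminus\{0\}$. By Lemma \ref{close} (\emph{i.}), along a subsequence $f_{y}(\rho\,\cdot)\to\varphi$ and $f_{y_{0}}(\rho\,\cdot)\to\varphi'$ in $C^{2}_{\rm loc}(\R^{3}\setminus\{0\})$, with $\varphi,\varphi'\in\T$. Since $|F(\rho x)|\le m|x|^{-\gamma}$, the $0$-homogeneous map $\varphi-\varphi'$ vanishes at infinity. Therefore $\varphi=\varphi'$.

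The maps $F(\rho\,\cdot)/m$ satisfy the rescaled version of \eqref{diff}, with right-hand side $cS^{-1}|x|^{-2-\gamma}$. The coefficients converge locally uniformly to those of the harmonic map system linearized at $\varphi$. By interior $W^{2,p}$ estimates, a subsequence converges in $C^{1}_{\rm loc}$ to a map $v$, which is tangent to $\m$ along $\varphi$. So $v$ is a Jacobi field on $\R^{3}\setminus\{0\}$, with $|v|\le|x|^{-\gamma}$ and $\max_{\Sp}|v|=1$.

Consider the component of $v$ along an eigensection of $J_{\varphi}$ with eigenvalue $\mu$. It is a linear combination of $|x|^{-1/2\pm\sqrt{\mu+1/4}}$, or of $|x|^{-1/2}$ and $|x|^{-1/2}\log|x|$ if $\mu=-\frac14$. A non-trivial combination is bounded by a multiple of $|x|^{-\gamma}$ on $(0,\infty)$ only if $\mu=\gamma^{2}-\gamma$. By $(\m3)$ we get $v=0$. This contradiction proves \eqref{wb}.

\medskip\noindent\emph{Step 3: conclusion.} Fix $\rho\in\DD$. For $\omega\le\omega(\rho)$, Taylor's formula and \eqref{nondeg}, followed by \eqref{seg} and \eqref{wb}, give
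\[
\frac{|\bar a(y)|}{c\rho}\le\max_{|x|=\rho}|f_{y_{0}}(x+\bar a(y))-f_{y_{0}}(x)|\le c(\rho)G+c\rho^{-\gamma}\big(H(y)+|\bar a(y)|\big).
\]
Since $\gamma<1$, a small $\rho=\rho(\texttt{data})$ allows us to absorb the last term. Hence $|\bar a(y)|\le cH(y)$. From \eqref{wb}, \eqref{diff} and interior estimates we now get $|F|+|x||\nabla F|\le cH(y)|x|^{-\gamma}$ for $2\rho_{y}\le|x|\le\frac12$. The $y$-derivatives are controlled through $D_{y}u=D_{L}u-\nabla u\,L$ and \eqref{ptw}. As $\gamma\le\frac12$, \eqref{sl} follows.
\end{proof}

\subsection{Decay of the excess}\label{S32}
\begin{proposition}\label{decay}
There is $c_{*}(\emph{\texttt{data}})$ with the following property. For every $\vartheta\in\DD$, $\vartheta\le2^{-7}$, there is $\omega\in(0,\vartheta]$ such that every normalized $\omega$-neck satisfies
\[
E(0,\vartheta)\le c_{*}\vartheta^{1/2}G .
\]
\end{proposition}

\begin{proof}
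Fix $\vartheta$ and a sequence of normalized $\omega$-necks with $\omega\to0$; we omit the index. It suffices to show that, along a subsequence, $E(0,\vartheta)\le(c\vartheta^{1/2}+o(1))G$ with $c=c(\texttt{data})$. We may assume that $y_{0}$ converges and that $u(x,y)\to\varphi(x)$, with $\varphi\in\T$. We proceed in four steps.

\medskip\noindent\emph{Step 1: blow-up.} On $\mathcal O:=\{0<|x|<1,\ |y|<\frac12\}$ consider the maps
\[
\tilde U(x,y):=G^{-1}\big[u(a(y_{0})+L(y-y_{0})+x,y)-f_{y_{0}}(x)\big]=G^{-1}\big[f_{y}(x-\bar a(y))-f_{y_{0}}(x)\big].
\]
They vanish at $y=y_{0}$, and $D_{y}\tilde U$ equals $G^{-1}D_{L}u$ up to an affine change of variables which tends to the identity. By \eqref{outer}, $G^{-1}D_{L}u$ is locally bounded in $\mathcal O$. It solves the linearization of \eqref{el}, with a right-hand side which is locally $O([A]/G)=o(1)$. By interior estimates, along a subsequence,
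\[
\tilde U\to U\quad\text{and}\quad G^{-1}D_{L}u\to D_{y}U\qquad\text{in }C^{1}_{\rm loc}(\mathcal O).
\]
The map $U$ is smooth and tangent to $\m$ along $\varphi$. With $\rho=|x|$, the components $v$ of $D_{y}U$ solve
\begin{equation}\label{jac}
\partial_{\rho}^{2}v+\frac2\rho\partial_{\rho}v+\Delta_{y}v=\rho^{-2}J_{\varphi}v .
\end{equation}

We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and the norm of $L^{2}(\Sp)$. The maps $\partial_{i}\varphi$, $i=1,2,3$, solve \eqref{jac} and are homogeneous of degree $-1$. So their restrictions to $\Sp$ span a subspace $X$ of $\ker J_{\varphi}$. We decompose
\[
U(\rho\,\cdot,y)=\rho^{-1}p(\rho,y)+\rho^{-1/2}q(\rho,y),\qquad p(\rho,y)\in X,\quad q(\rho,y)\perp X .
\]
For $|h|\le\frac18$ and $|y|<\frac38$, set $p^{h}(\rho,y):=p(\rho,y+h)-p(\rho,y)$, and define $q^{h}$ in the same way. By \eqref{jac},
\begin{equation}\label{pq}
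\partial_{\rho}^{2}p^{h}+\Delta_{y}p^{h}=0,\qquad \partial_{\rho}^{2}q^{h}+\frac1\rho\partial_{\rho}q^{h}+\Delta_{y}q^{h}=\rho^{-2}\big(J_{\varphi}+\tfrac14\big)q^{h}.
\end{equation}
For a fixed $\rho<\frac14$ and small $\omega$, Lemma \ref{slices} gives
\[
\big|\tilde U(x,y)+G^{-1}\nabla\varphi(x)\bar a(y)\big|\le c\rho^{-1/2}H(y)/G\quad\text{on }\{|x|=\rho\},\qquad |\bar a(y)|\le cH(y).
\]
Since $\int_{B'_{1/2}}H\le cG$, we conclude that
\begin{equation}\label{l1}
\int_{B'_{1/2}}\big(\|p(\rho,y)\|+\|q(\rho,y)\|\big) \ dy\le c\qquad\text{for all }\rho\in(0,\tfrac14).
\end{equation}

\medskip\noindent\emph{Step 2: a boundary condition on the axis.} Let $\zeta\in C^{\infty}_{c}(B'_{1/2})$ have zero integral, and set $p_{\zeta}(\rho):=\int\zeta(y)p(\rho,y)\,dy$. As $\zeta$ is the divergence of a compactly supported field, \eqref{jac} gives $p_{\zeta}''=-p_{\Delta\zeta}$. This is bounded by \eqref{l1}, so $p_{\zeta}'(0^{+})$ exists. We claim that
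\begin{equation}\label{neu}
p_{\zeta}'(0^{+})=0 .
\end{equation}
Let
\[
T^{\alpha}_{\beta}:=\big(A(0,u)Du\cdot Du\big)\delta^{\alpha}_{\beta}-2\big(A(0,u)Du\big)^{\alpha}\cdot\partial_{\beta}u
\]
be the stress tensor with frozen coefficients. Inner variations and Lemma \ref{basic} (\emph{i.}) yield $|\int T^{\alpha}_{\beta}\partial_{\alpha}Y^{\beta}|\le c[A]\|Y\|_{C^{1}}$ for $Y\in C^{\infty}_{c}(B_{1},\R^{n})$. Fix $R<\frac18$, $i\in\{1,2,3\}$ and a smooth non-increasing function $\chi$, equal to $1$ on $[0,R/2]$ and to $0$ on $[R,\infty)$. We choose
\[
Y=\zeta(y)\chi(|\tilde x|)e_{i},\qquad \tilde x:=x-a(y_{0})-L(y-y_{0}).
\]
Then $\mathrm{(I)}+\mathrm{(II)}=o(G)$, where the derivative falls on $\chi$ in (I) and on $\zeta$ in (II).

In the coordinates $(\tilde x,y)$, the integrand of (I) is $\zeta(y)$ times a function of $(\tilde x,u,Du)$ supported in $\{R/2\le|\tilde x|\le R\}$. Since $\int\zeta=0$, we can subtract the value of this function at $(\tilde x,y_{0})$. Between the two points, the increments of $u$ and $\nabla u$ are $G\tilde U$ and $G\nabla\tilde U$. The increment of $D_{y}u$ is $O(G)$ by \eqref{outer}. It does not contribute in the limit, because $A\to\mathrm{Id}$, $L\to0$ and $D_{y}\varphi=0$. Therefore
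\[
G^{-1}\mathrm{(I)}\to2\int\zeta(y)\chi'(|x|)\Big(\nabla\varphi\cdot\nabla U\,\frac{x_{i}}{|x|}-\partial_{\rho}U\cdot\partial_{i}\varphi\Big) \ dx\,dy .
\]
We integrate the first term by parts on each sphere $\{|x|=\rho\}$, using that $\Delta\varphi$ is normal to $\m$ and $U$ is tangent. The integral of the bracket over that sphere equals
\[
-\langle U(\rho\,\cdot,y),\partial_{i}\varphi\rangle-\rho\,\partial_{\rho}\langle U(\rho\,\cdot,y),\partial_{i}\varphi\rangle=-\langle\partial_{\rho}p,\partial_{i}\varphi\rangle .
\]
Hence
\begin{equation}\label{termI}
G^{-1}\mathrm{(I)}\to-2\int_{R/2}^{R}\chi'(\rho)\langle p_{\zeta}'(\rho),\partial_{i}\varphi\rangle \ d\rho .
\end{equation}

Next, let $\mathbf t:=(T^{3+l}_{i})_{l=1}^{k}$. Since $\int D\zeta=0$, we have $\mathrm{(II)}=\int D\zeta(y)\cdot(\mathcal N(y)-\mathcal N_{0})\,dy$, where
\[
\mathcal N(y):=\int\chi(|x+\bar a(y)|)\,\mathbf t(a(y)+x,y) \ dx,\qquad \mathcal N_{0}:=\int_{|x|\ge r(y_{0})}\chi(|x|)\,\mathbf t(a(y_{0})+x,y_{0}) \ dx .
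\]
On $\{R/4\le|x|\le2R\}$ we have $\mathbf t=o(1)$. So replacing $\chi(|x+\bar a(y)|)$ by $\chi(|x|)$ costs $o(1)H(y)$. On $\{2\rho_{y}\le|x|\le R\}$ the two values of $\mathbf t$ differ by at most $cH(y)|x|^{-5/2}$, by \eqref{sl}. Finally, $|\mathbf t(a(y)+x,y)|\le c|x|^{-2}$ for $r(y)\le|x|\le1$, and the same holds at $y_{0}$. Altogether,
\[
|\mathcal N(y)-\mathcal N_{0}|\le\big(cR^{1/2}+o(1)\big)H(y)+c\rho_{y}+c\int_{|x-a(y)|<r(y)}|Du(x,y)|^{2} \ dx .
\]
Here $\rho_{y}\le\omega^{1-\gamma}\rho_{y}^{\gamma}=o(1)H(y)$. To integrate the last term, we use Vitali's lemma to cover the support of $\zeta$ by balls $B'_{r_{j}/2}(y_{j})$, with $r_{j}:=r(y_{j})$, such that the balls $B'_{r_{j}/10}(y_{j})\subset B'_{1/2}$ are disjoint. On $B'_{r_{j}/2}(y_{j})$ we have $r_{j}/2\le r\le2r_{j}$ and, by \eqref{alip}, $|a-a(y_{j})|\le r_{j}$. By Lemma \ref{basic} (\emph{i.}), the integral of the last term over the support of $\zeta$ is at most
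\[
c\sum_{j}\int_{B_{4r_{j}}(a(y_{j}),y_{j})}|Du|^{2} \ dz\le c\sum_{j}r_{j}^{k+1}\le c\int_{B'_{1/2}}r \ dy\le c\omega^{1-\gamma}G .
\]
Thus $\limsup G^{-1}|\mathrm{(II)}|\le cR^{1/2}\|D\zeta\|_{L^{\infty}}$. We combine this with \eqref{termI} and let $R\to0$. This proves \eqref{neu}.

\medskip\noindent\emph{Step 3: regularity of the limit.} Testing $p^{h}$ with a function of $y$ amounts to testing $p$ with a function of zero integral. By \eqref{pq} and \eqref{neu}, the even extension of $p^{h}$ across $\{\rho=0\}$ is therefore harmonic in the sense of distributions. By \eqref{l1}, its $C^{2}$ norm on $\mathcal O':=\{\rho<\frac18,\ |y|<\frac14\}$ is at most $c$.

Let $\tilde q$ be a mollification of $q^{h}$ in $y$. We regard it as a function of $(\xi,y)\in\R^{2}\times\R^{k}$, with $\rho=|\xi|$. By \eqref{pq} and \eqref{hardy}, $\langle\Delta\tilde q,\tilde q\rangle\ge0$ for $\xi\ne0$, and the same is true of $D_{y}\tilde q$. Hence
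\[
\Delta\|\tilde q\|\ge0,\qquad \Delta\|\tilde q\|^{2}\ge2\|D_{y}\tilde q\|^{2},\qquad \Delta\|D_{y}\tilde q\|^{2}\ge0\qquad\text{for }\xi\ne0 .
\]
By \eqref{l1} these three functions are bounded, with a bound depending on the mollifier. The set $\{\xi=0\}$ has codimension two, so it is removable for bounded subharmonic functions, and the inequalities hold across it. We use them in turn, on smaller and smaller domains. The first one and \eqref{l1} give $\sup\|\tilde q\|\le c$. The second gives $\int\|D_{y}\tilde q\|^{2}\le c$. The third gives $\sup\|D_{y}\tilde q\|\le c$. These constants do not depend on the mollifier, so $\|q^{h}\|+\|D_{y}q^{h}\|\le c$ on $\mathcal O'$. We now apply the identity
\[
D_{y}q\,h=q^{h}-\int_{0}^{1}D_{y}q^{th}\,h \ dt,
\]
and its analogue for $p$, with $|h|=\frac18$. We find that, on $\mathcal O'$, $\|D_{y}q\|\le c$ and $D_{y}p$ is Lipschitz with constant $c$.

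\medskip\noindent\emph{Step 4: conclusion.} By the definition of $X$, there is a matrix $L_{*}$ such that $D_{y}p(0,0)=-\nabla\varphi\,L_{*}$ on $\Sp$. The components of $v:=D_{y}U+\nabla\varphi\,L_{*}$ solve \eqref{jac}. By \emph{Step 3},
\[
\|v(\rho\,\cdot,y)\|\le c\,\frac{\rho+|y|}{\rho}+c\rho^{-1/2}\le c\vartheta^{-1/2}\qquad\text{for }\vartheta/16\le\rho\le8\vartheta,\ |y|\le2\vartheta .
\]
Interior estimates, which are uniform for $\varphi\in\T$, give $\vartheta|v|+\vartheta^{2}|Dv|\le c\vartheta^{1/2}$ on $Q(0,\vartheta)$. On this set $G^{-1}D_{L+GL_{*}}u\to v$ in $C^{1}$. Hence $E(0,\vartheta)\le(c\vartheta^{1/2}+o(1))G$, as required.
\end{proof}

As a consequence, the first power of the excess is summable over the whole neck.

\begin{corollary}\label{sum}
There is $\omega_{0}(\emph{\texttt{data}})>0$ with the following property. For every $\kappa>0$ there is $\tau>0$ such that, if an $\omega_{0}$-neck satisfies $\{r\le3\}\subset B'_{6}$, $[A]\le\tau$ and $\sup E\le\tau$, then
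\[
\mathcal I:=\int_{\R^{k}}\ \sum_{s\in\DD,\ s\ge r(y)}E(y,s) \ dy\le\kappa .
\]
\end{corollary}

\begin{proof}
Since $\inf r>0$, $\mathcal I$ is finite. Let $\vartheta$ be as in Proposition \ref{decay}, let $\omega_{0}\le\omega_{1}$ be the corresponding constant, and let $\ell\in(0,\omega_{0}]$. A pair $(y,s)$ with $s\ge r(y)$ will be called \emph{deep} if $s':=s/\vartheta\le1$ and $r\le\ell s'$ on $B'_{s'}(y)$. In this case, rescaling by $s'$ about $(a(y),y)$ produces a normalized neck. Therefore
\[
E(y,s)\le c_{*}\vartheta^{1/2}\bigg\{(\tau s')^{1/2}+\frac{1}{(s')^{k}}\int_{B'_{s'/2}(y)}\bigg[\Big(\frac{r(y')}{s'}\Big)^{\gamma}+\sum_{r(y')\le s''\le s'}\Big(\frac{s''}{s'}\Big)^{\gamma}E(y',s'')\bigg] dy'\bigg\}.
\]
We integrate in $y$ and sum the geometric series in $s'$, recalling that $r(y')\le\ell s'$. The deep pairs contribute to $\mathcal I$ at most $c\vartheta^{1/2}(\tau^{1/2}+\ell^{\gamma}+\mathcal I)$. We fix $\vartheta$ so that $c\vartheta^{1/2}\le\frac12$. This determines $\omega_{0}$.

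If $s\le\vartheta$ and $(y,s)$ is not deep, some $y'\in B'_{s'}(y)$ has $\ell s'<r(y')\le2s'$. Then $B'_{2s'}(y)$ contains a ball of radius $\ell s'/2$ on which $\ell s'/2\le r\le3s'$. By Fubini's theorem, the set of such $y$ has measure at most $c\ell^{-k}|\{\ell s'/2\le r\le3s'\}|$. The sum of these measures over $s$ is at most $c(\ell)$, and only boundedly many scales exceed $\vartheta$. We conclude that
\[
\mathcal I\le\tau^{1/2}+\ell^{\gamma}+c(\ell)\tau .
\]
It remains to choose first $\ell$ and then $\tau$.
\end{proof}

\subsection{A packing estimate}
From now on we allow $k=0$ again, and we assume $(\m3)$ only if $k\ge1$.

\begin{proposition}\label{pack}
There are $\eps>0$ and $c_{0}$, depending on \emph{\texttt{data}}, with the following property. Let $Z\subset B_{2}$. For $z\in Z$ let $r_{z}\in\DD\cup\{0\}$ be such that $B_{s}(z)$ is $\eps$-cylindrical for all $s\in\DD$ with $s>r_{z}$. Then there are radii $R_{z}\in\DD\cup\{0\}$, $R_{z}\ge r_{z}$, and a countable set $\C\subset\{z\in Z\colon R_{z}>0\}$ such that:
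\begin{itemize}
\item[i.] the set $\{z\in Z\colon R_{z}=0\}$ lies in a $k$-dimensional Lipschitz graph (a point, if $k=0$), and the rest of $Z$ is covered by the balls $B_{R_{z}}(z)$, $z\in\C$;
\item[ii.] $\sum_{z\in\C}R_{z}^{k}\le c_{0}$ and $\sum_{z\in\C,\,R_{z}>r_{z}}R_{z}^{k}\le\frac14$;
\item[iii.] if $k\ge1$, $\sigma\in(0,1]$ and, for each $s\in\DD$, $P_{s}$ is an $s$-separated set of points $z\in Z$ such that $R_{z}\le s/16$ and $B_{s}(z)$ is $\sigma$-rough, then $\sum_{s}s^{k}\,\#P_{s}\le c_{0}/\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
We use a small number $\omega'=\omega'(\texttt{data})$, and $o(1)$ now refers to $\eps\to0$.

\medskip\noindent\emph{Step 1: stopping radii.} For $s>r_{z}$, let $V(z,s)$ be an axis for $B_{s}(z)$. Set $Z':=\{z\in Z\colon r_{z}<1\}$. By Lemma \ref{close} (\emph{ii.}), after a rotation we have $d(V(z,s),V_{0})=o(1)$ whenever $z\in Z'$, $s>r_{z}$ and $s\ge\frac18$. Let $R_{z}$ be the largest $s\in\DD$ such that $s>r_{z}$ and $d(V(z,s),V_{0})>\omega'$. If there is no such $s$, let $R_{z}:=r_{z}$. For small $\eps$, $R_{z}>r_{z}$ implies $R_{z}\le\frac1{16}$.

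Write $z=(x_{z},y_{z})$. Let $z,z'\in Z'$ be distinct, with $|z-z'|\ge\max\{R_{z},R_{z'}\}$. We apply Lemma \ref{close} (\emph{ii.}) at the smallest $s\in\DD$ exceeding $|z-z'|$, or at $s=1$ if there is none. It gives $|x_{z}-x_{z'}|\le(\omega'+o(1))|z-z'|$, and so
\begin{equation}\label{cone}
|z-z'|\le2|y_{z}-y_{z'}| .
\end{equation}
In particular, $\{R_{z}=0\}$ lies in a Lipschitz graph over $V_{0}$.

For $s=1,\frac12,\dots$ in turn, we put in $\C$ a maximal $s$-separated set among the points with $R_{z}=s$ which are not covered by the balls already chosen. Then (\emph{i.}) holds, and distinct points of $\C$ satisfy $|z-z'|\ge\max\{R_{z},R_{z'}\}$. At most $c$ of them have $R_{z}=1$. If $k=0$, then $R_{z}=r_{z}$ for all $z$, and $\#(\C\cap Z')\le1$ by \eqref{cone}, so the proof is complete. Let $k\ge1$. By \eqref{cone}, the balls $B'_{R_{z}/4}(y_{z})$, $z\in\C\cap Z'$, are disjoint. This gives the first bound in (\emph{ii.}). For the remaining claims we may assume that $Z'\ne\emptyset$.

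\medskip\noindent\emph{Step 2: construction of a neck.} For $h\in(0,1)$ we set
\[
r(y):=h+\inf_{z\in Z'}\big(4R_{z}+|y-y_{z}|\big).
\]
Then $\{r\le3\}\subset B'_{6}$. Countably many of the open sets $\{y\colon4R_{z}+|y-y_{z}|<r(y)\}$ cover $\R^{k}$. So we can choose, in a Borel way, a point $z(y)\in Z'$ satisfying this inequality, and we let $a(y):=x_{z(y)}$.

Let $s\in\DD$, $s\ge r(y)$. The ball $B_{s}(z(y))$ is $\eps$-cylindrical, its axis is within $\omega'$ of $V_{0}$, and $(a(y),y)-z(y)$ is a vector of $V_{0}$ of length less than $s$. Recall that $\T$ is compact and that rigid motions act continuously on $W^{1,2}_{\rm loc}$. Hence $(a,r)$ is an $\omega_{0}$-neck, provided that $\omega'$ and $\eps$ are small.

Let $\hat L(y,s)$ be the matrix whose graph is $V(z(y),s)$. The set $Q(y,s)$ has distance at least $s/16$ from $z(y)+V(z(y),s)$. We use $\hat L(y,s)$ as a competitor in the definition of $E$. Lemma \ref{close} (\emph{i.}) and \eqref{coer} give
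\begin{equation}\label{hat}
E(y,s)+|L(y,s)-\hat L(y,s)|=o(1).
\end{equation}
Also $[A]\le\eps$. By Corollary \ref{sum}, $\mathcal I=o(1)$ uniformly in $h$.

\medskip\noindent\emph{Step 3: tilted balls.} Let $z\in\C$ with $R_{z}>r_{z}$ and $R_{z}\ge h$. Let $y\in B'_{R_{z}/4}(y_{z})$ and $s:=8R_{z}$, so that $r(y)\le s$. By \eqref{cone}, $|z(y)-z|\le4s$. By Lemma \ref{close} (\emph{ii.}), $d(V(z(y),s),V(z,R_{z}))=o(1)$. Together with \eqref{hat}, this gives $|L(y,s)|\ge\omega'/2$, whereas $|L(y,1)|=o(1)$. By \eqref{tilt}, $\sum_{s'\ge s}E(y,s')\ge\omega'/c$. We integrate over the disjoint balls $B'_{R_{z}/4}(y_{z})$ and obtain
\[
\sum_{z\in\C,\ R_{z}>r_{z},\ R_{z}\ge h}R_{z}^{k}\le c\,\mathcal I/\omega'\le\frac14
\]
for small $\eps$. Letting $h\to0$ completes the proof of (\emph{ii.}).

\medskip\noindent\emph{Step 4: rough balls.} Let $z\in P_{s}$, $s\ge2h$ and $y\in B'_{s/4}(y_{z})$. Then $r(y)\le s$. As above $|z(y)-z|\le4s$, and Lemma \ref{close} (\emph{ii.}) gives $|a(y)-x_{z}|\le s$. So the ball of radius $s/4$ centred at $(a(y)+se_{1},y)$ lies in $Q(y,s)\cap B_{4s}(z)$. We apply \eqref{rough} to this ball, with $V$ the graph of $L(y,s)$. We find $\sigma\le cE(y,s)^{2}$, and hence $E(y,s)\ge\sigma/c$. For each $s$, the balls $B'_{s/4}(y_{z})$, $z\in P_{s}$, are disjoint by \eqref{cone}. Therefore $\sum_{s\ge2h}s^{k}\#P_{s}\le c\,\mathcal I/\sigma$. Claim (\emph{iii.}) follows as $h\to0$.
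\end{proof}

\section{Dimension reduction}\label{S4}
We now cover the singular set by balls on which the scaled energy has dropped by a fixed amount. The energy may also increase, and the balls on which this happens have to be estimated separately.

\subsection{A covering lemma}
Let $\eps$ and $c_{0}$ be as in Proposition \ref{pack}. There is $c_{1}(n)$ such that, for every $\eta\in(0,\frac12]$, a subset of a ball of radius $2s$ lying within $2\eta s$ of a $(k-1)$-plane is covered by at most $c_{1}\eta^{1-k}$ balls of radius $\eta s$ centred in that subset. We fix $\eta$ so that $c_{0}c_{1}\eta\le\frac14$, and we let $\lambda$ be given by Lemma \ref{split} for $\eps$ and $\eta$. All these constants depend on \texttt{data}.

The \emph{level} of a ball is
\[
\Theta(B_{s}(z)):=\sup_{w\in B_{4s}(z)}\theta(w,s/\lambda).
\]
The \emph{content} of a family of balls is the sum of the $k$-th powers of their radii. Given $\rr\ge0$, we call a ball \emph{final} if its radius is at most $\rr/\lambda$.

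\begin{lemma}\label{cover}
There is $c_{2}(\emph{\texttt{data}})$ with the following property. Let $I\subset(0,\infty)\setminus\mathcal D$ be a compact interval, let $\kappa\in(0,1)$, and let $\delta$ be small in terms of \emph{\texttt{data}}, $I$ and $\kappa$. Suppose that
\[
u\in\K_{\delta},\qquad 0\le\rr<2\lambda,\qquad Z\subset Z_{\rr}\cap B_{2},\qquad t\in I,\qquad \Theta(B_{2})\le t-\kappa .
\]
Then $Z$ is covered by a subset of a $k$-dimensional Lipschitz graph, which is empty if $\rr>0$, and by four families of balls with centres in $Z$ and radii in $[\lambda\rr,1]$:
\begin{itemize}
\item[1.] final balls, of content at most $c_{2}$;
\item[2.] balls of level at most $t-\lambda$, of content at most $c_{2}$;
\item[3.] balls of level at most $t+\kappa$, of content at most $\frac12$;
\item[4.] further balls, of content at most $\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
For $z\in Z$, let $r_{z}$ be the largest $s\in\DD$ for which one of the following occurs:
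\[
\text{(a) } s\le\rr/\lambda;\qquad \text{(b) } \Theta(B_{s}(z))>t;\qquad \text{(c) } B_{s}(z)\text{ is not $\eps$-cylindrical}.
\]
If there is no such $s$, let $r_{z}:=0$. Note that $r_{z}\ge\rr/(2\lambda)$. We apply Proposition \ref{pack}, which provides the Lipschitz graph. The balls with $R_{z}>r_{z}$ have level at most $t$ and content at most $\frac14$. We put them in the third family. The balls with $R_{z}=r_{z}$ for which (a) occurs form the first family. Two cases remain.

\medskip\noindent\emph{Case 1: neither \emph{(a)} nor \emph{(b)} occurs at $s=R_{z}=r_{z}$.} Then (c) occurs, and Lemma \ref{split} provides a $(k-1)$-plane. We cover the points of $Z\cap B_{s}(z)$ within $2\eta s$ of it by at most $c_{1}\eta^{1-k}$ balls $B_{\eta s}(z')$. Since $B_{4\eta s}(z')\subset B_{4s}(z)$, Lemma \ref{slow} shows that their level is at most $t+\kappa$. We put them in the third family. Their total content, over all $z\in\C$, is at most $c_{0}c_{1}\eta\le\frac14$.

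We cover the other points of $Z\cap B_{s}(z)$ by at most $c\lambda^{-2n}$ balls $B_{\lambda^{2}s}(z')$ centred among them. Any $w\in B_{4\lambda^{2}s}(z')$ lies in $B_{4s}(z)$, at distance greater than $\eta s$ from the plane. Hence
\[
\theta(w,\lambda s)<\theta(w,s/\lambda)-\lambda\le t-\lambda .
\]
These balls form the second family.

\medskip\noindent\emph{Case 2: \emph{(b)} occurs at $R_{z}=r_{z}$, and \emph{(a)} does not.} Let $\C_{b}\subset\C$ be the set of these centres. For $z\in\C_{b}$ there is $w_{z}\in B_{4r_{z}}(z)$ with $\theta(w_{z},r_{z}/\lambda)>t$. By the maximality of $r_{z}$, we have $\theta(w_{z},s/\lambda)\le t$ for all $s\in\DD$ with $s>r_{z}$.

Let $\sigma$ be given by Lemma \ref{gap}. Choose $\eta'$ with $c_{0}c_{1}\eta'\le\sigma\kappa$, and let $\lambda'$ be given by Lemma \ref{split} for $\sigma/4$ and $\eta'$. Set
\[
\tau:=\tfrac12\min\{\kappa,\sigma,\lambda'\},\qquad m:=16/(\lambda\lambda'\sigma).
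\]
For small $\delta$, Lemma \ref{slow} gives $\theta(w_{z},s/\lambda)>t-\tau$ whenever $r_{z}\le s\le\min\{2m^{2}r_{z},2\}$. Since $\theta(w_{z},2/\lambda)\le\Theta(B_{2})\le t-\kappa$, it follows that $m^{2}r_{z}<1$. Thus
\begin{equation}\label{pinch}
t-\tau<\theta(w_{z},s/\lambda)\le t\qquad\text{for all }s\in\DD\text{ with }r_{z}<s\le m^{2}r_{z}.
\end{equation}
Put $s_{z}:=mr_{z}$. By the choice of $m$, \eqref{pinch} applies to the four radii $\sigma s_{z}$, $s_{z}/\sigma$, $\lambda's_{z}$ and $s_{z}/\lambda'$. If $k=0$, Lemma \ref{gap} shows that $\C_{b}$ is empty. If $k\ge1$, it shows that $B_{s_{z}}(z)$ is $\sigma$-rough. For $s\in\DD$, let $P_{s}$ be a maximal $s$-separated subset of $\{z\in\C_{b}\colon s_{z}=s\}$. By Proposition \ref{pack} (\emph{iii.}),
\begin{equation}\label{parents}
\sum_{s\in\DD}s^{k}\,\#P_{s}\le c_{0}/\sigma .
\end{equation}

Let $\bar z\in P_{s}$. The ball $B_{s}(\bar z)$ is not $(\sigma/4)$-cylindrical, and $s\ge\rr/\lambda'$. Consider the points $z\in\C_{b}\cap B_{s}(\bar z)$ with $s_{z}=s$. By \eqref{pinch} and Lemma \ref{split}, all the corresponding $w_{z}$ lie within $\eta's$ of one $(k-1)$-plane. As $5r_{z}=5s/m\le\eta's$, the balls $B_{r_{z}}(z)$ lie in $B_{2s}(\bar z)$ and within $2\eta's$ of this plane. We cover the part of $Z$ which they contain by at most $c_{1}(\eta')^{1-k}$ balls of radius $\eta's$. As $s$ and $\bar z$ vary, these balls cover $Z\cap\bigcup_{z\in\C_{b}}B_{r_{z}}(z)$. They form the fourth family. By \eqref{parents}, its content is at most $c_{0}c_{1}\eta'/\sigma\le\kappa$.
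\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
Lemma \ref{cover} requires $(\m3)$ only when $n\ge4$, so we can prove the two theorems together. The argument has four steps.

\medskip\noindent\emph{Step 1: choice of the constants.} Let $l$ be an integer such that $(l-1)\lambda/2\ge\Lambda$. By Lemma \ref{sard}, we can choose non-degenerate intervals
\[
I_{i}=[t_{i},t_{i}']\subset\big((l-i)\lambda/2,\,(l-i+1)\lambda/2\big)\setminus\mathcal D,\qquad i=1,\dots,l .
\]
They satisfy
\begin{equation}\label{levels}
t_{1}\ge\Lambda,\qquad t_{i}'-\lambda\le t_{i+1}\ \text{ for } i<l,\qquad t_{l}'-\lambda<0 .
\end{equation}
Let $\nu\ge1$ be an integer, to be fixed in \emph{Step 3} in terms of \texttt{data}, and set
\[
\kappa:=\min\Big\{2^{-\nu},\ \min_{i}\frac{t_{i}'-t_{i}}{2\nu}\Big\}.
\]
Let $\delta\le\min\{\bar\delta,\lambda/8\}$ be admissible in Lemma \ref{cover} for $\kappa$ and for every $I_{i}$. We put $\delta_{0}:=\delta/2$.

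Now let $u$ and $K$ be as in the statement. By (A1)--(A2), there is $s_{0}\in(0,1]$, independent of $u$, such that $u_{z,s/2}\in\K_{\delta}$ for all $z\in K$ and $s\le s_{0}$. Fix $0\le\rr<\lambda s_{0}$. All the balls below are centred in $K$ and have radii in $[\lambda\rr,s_{0}]$. By Lemma \ref{basic} (\emph{i.}), their level is at most $\Lambda$. If such a ball $B$, of radius $s$, is not final, we can apply Lemma \ref{cover} to $Z_{\rr}\cap K\cap B$ after rescaling. The contents are then multiplied by $(s/2)^{k}\le s^{k}$. Final balls are set aside as soon as they appear. Lipschitz graphs appear only if $\rr=0$, and we do not mention them until \emph{Step 4}.

\medskip\noindent\emph{Step 2: lowering the level.} Let $B$ have radius $s$ and level at most $t_{i}$. We apply Lemma \ref{cover} with $t=t_{i}+\kappa$. To the balls of the third family we apply it with $t=t_{i}+3\kappa$, and we continue in this way for $\nu$ rounds. By the choice of $\kappa$, all these values of $t$ lie in $I_{i}$. The content of the third family is at least halved at every round. Hence $Z_{\rr}\cap K\cap B$ is covered by:
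\begin{itemize}
\item final balls, of content at most $2(c_{2}+1)s^{k}$;
\item balls of level at most $t_{i}'-\lambda$, of content at most $2c_{2}s^{k}$;
\item remaining balls, of content at most $(2\kappa+2^{-\nu})s^{k}\le3\cdot2^{-\nu}s^{k}$.
\end{itemize}
By \eqref{levels}, the balls of the second kind have level at most $t_{i+1}$ if $i<l$. There are none if $i=l$.

\medskip\noindent\emph{Step 3: iteration.} Every ball $B$ has level at most $t_{1}$. We apply \emph{Step 2} to $B$ with $i=1$, then to the balls of the second kind with $i=2$, and so on up to $i=l$. We obtain a covering of $Z_{\rr}\cap K\cap B$ by final balls of content at most $c_{3}s^{k}$ and by remaining balls of content at most $c_{3}2^{-\nu}s^{k}$. The constant $c_{3}$ depends only on $c_{2}$ and $l$, and not on $\nu$. We fix $\nu$ so that $c_{3}2^{-\nu}\le\frac12$. This determines $\delta_{0}=\delta_{0}(\texttt{data})$.

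We repeat the whole construction on the remaining balls. After $j$ repetitions, the final balls have content at most $2c_{3}s^{k}$, and the remaining ones have content at most $2^{-j}s^{k}$.

\medskip\noindent\emph{Step 4: conclusion.} We start from a finite covering of $K$ by balls of radius $s_{0}$ centred in $K$.

If $\rr>0$, all radii are at least $\lambda\rr$, so no remaining ball is left after finitely many repetitions. Hence $Z_{\rr}\cap K$ is covered by at most $c\rr^{3-n}$ balls of radius $\rr/\lambda$, with $c=c(n,\m,A,K,\Omega)$. Up to a null set, both sets in \eqref{main} are contained in $Z_{\rr}\cap K$. This proves \eqref{main} for $\rr<\lambda s_{0}$. For larger $\rr$ it is trivial. Since $\Sigma(u)\subset Z_{\rr}$ for every $\rr$, the same covering gives $\mathcal H^{n-3}(\Sigma(u)\cap K)\le c$.

If $\rr=0$, there are no final balls, and the construction produces countably many $k$-dimensional Lipschitz graphs. For every $j$, the part of $\Sigma(u)\cap K$ outside these graphs is covered by balls of content at most $c2^{-j}$. It is therefore $\mathcal H^{n-3}$-negligible. As $K$ is arbitrary, $\Sigma(u)$ is countably $(n-3)$-rectifiable. \hfill$\square$

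\end{document}
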